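\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\Tor}{\mathfrak{Tor}}
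\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\holim}{holim}

\title[Torelli spaces in all genera and all degrees]{Torelli spaces of high-dimensional manifolds\\ in all genera and all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$ and every $g\geq 0$, we show that an explicit algebra of decorated graphs is a real Sullivan model for the classifying space of the Torelli group of $\sharp^g(S^n\times S^n)$ relative to a disc. This describes its cohomology, with the action of the arithmetic group, in all degrees. The proof combines configuration space integrals, the stable calculation of Kupers and Randal-Williams, and the multiple disjunction theorem of Goodwillie and Klein. As a corollary, the Miller--Morita--Mumford classes account for the invariant cohomology at least up to degree $2g$. The case $g=0$ expresses all rational homotopy groups of $B\Diff_\partial(D^{2n})$ in terms of Kontsevich's graph complex.
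\end{abstract}

\maketitle

\section{Introduction}

Fix $n\geq 3$, put $W_g=\sharp^g(S^n\times S^n)$, and let $W_{g,1}$ be the complement of an open disc in $W_g$. The \emph{Torelli group} $\Tor^{2n}_{g,1}$ is the kernel of the action of $\Diff_\partial(W_{g,1})$ on $H_n(W_{g,1};\bZ)$. The image $\Gamma_g$ of this action is an arithmetic subgroup of $\bG_g=\mathrm{O}_{g,g}$ ($n$ even) or $\bG_g=\mathrm{Sp}_{2g}$ ($n$ odd), so we have a fibre sequence
\begin{equation}\label{eq:fib}
B\Tor^{2n}_{g,1}\lra B\Diff_\partial(W_{g,1})\lra B\Gamma_g .
\end{equation}

Ebert and Randal-Williams \cite{ERW} proved that
\begin{equation}\label{eq:ERW}
H^*(B\Diff_\partial(W_{g,1});\bQ)/\big(\operatorname{Im}H^{>0}(B\Gamma_g;\bQ)\big)\lra H^*(B\Tor^{2n}_{g,1};\bQ)^{\Gamma_g}
\end{equation}
is an isomorphism in degrees up to about $\min(g/2,2n/3)$. Kupers and Randal-Williams \cite{KRW1,KRW2} removed the dependence on $n$, and computed the whole ring $H^*(B\Tor^{2n}_{g,1};\bQ)$ in a range of degrees growing with $g$. In this paper we dispense with the range altogether.

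The answer is a commutative differential graded algebra $\sM_g$, defined precisely in \S\ref{sec:algebra}. Let $\cH_g=H^n(W_g;\bQ)$. Consider graphs without loops or multiple edges, whose vertices are labelled by products of elements of $\cH_g$ and of Pontrjagin classes $p_i$ with $n/4<i<n$. A vertex without a Pontrjagin class must carry at least three edges and elements of $\cH_g$ in total, and an isolated vertex must have a label of degree $>2n$. A graph has degree
\[
(2n-1)\cdot\#\{\text{edges}\}-2n\cdot\#\{\text{vertices}\}+(\text{total degree of the labels}).
\]
The differential contracts an edge, or replaces it by the dual of the intersection form. To obtain $\sM_g$ we adjoin, for each $i>n/2$, a generator $\sigma_i$ of degree $4i-2n-1$ which kills the vertex labelled by the Hirzebruch class $\cl_i$.

\begin{MainThm}\label{thmA}
For all $n\geq 3$ and $g\geq 0$ there is a quasi-isomorphism of commutative differential graded algebras
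\[
I:\sM_g\otimes\bR\lra\cA^*(B\Tor^{2n}_{g,1})
\]
to the de Rham algebra, and it is $\Gamma_g$-equivariant on cohomology. In particular, in every degree $q$ there are isomorphisms
\[
H^q(B\Tor^{2n}_{g,1};\bQ)\cong H^q(\sM_g),\qquad H^q(B\Tor^{2n}_{g,1};\bQ)^{\Gamma_g}\cong H^q(\sM_g^{\Gamma_g}),
\]
the first being an isomorphism of $\Gamma_g$-representations.
\end{MainThm}

Each degree of $\sM_g$ is finite-dimensional, so every one of these groups is reduced to a finite calculation. We claim the multiplicative statement only over $\bR$.

Our first application concerns the invariants. Write $\bQ[\kappa_c]$ for the polynomial ring on the Miller--Morita--Mumford classes $\kappa_c$, where $c$ runs through the monomials of degree $>2n$ in the Euler class $e$ and the $p_i$ with $n/4<i<n$. Put
\[
a=\lceil\tfrac{n+1}{4}\rceil,\qquad \delta=\min(\tfrac n3,\,4a-n)\geq 1,\qquad
N_g=\begin{cases}\delta(2g+2)&n\text{ odd},\\ \delta(4g+2)&n\text{ even}.\end{cases}
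\]

\begin{MainThm}\label{thmB}
Let $g\geq 2$.
\begin{enumerate}[(i)]
\item The map $\bQ[\kappa_c]/(\kappa_{\cl_i}\mid i>n/2)\to H^*(B\Tor^{2n}_{g,1};\bQ)^{\Gamma_g}$ is an isomorphism in degrees $*<N_g-1$, in particular for $*\leq 2g$. If $n$ is odd and $n\neq5$, it is not injective in degree $N_g$.
\item If $g\geq4$, then \eqref{eq:ERW} and the map $\bQ[\kappa_c]\to H^*(B\Diff_\partial(W_{g,1});\bQ)$ are isomorphisms in degrees $*<g$ for $n$ odd, and $*<g-1$ for $n$ even.
\end{enumerate}
\end{MainThm}

For the last map, the range of Galatius and Randal-Williams \cite{GRW1,GRW2} is $*\leq(g-3)/2$; see Sierra \cite{Sie} for improvements of it.

Our second application is the case $g=0$, where the Torelli group is $\Diff_\partial(D^{2n})$. Let $\GC_{2n}$ be Kontsevich's graph complex. It is spanned by the connected unlabelled graphs as above, all of whose vertices are at least trivalent, and its differential contracts edges.

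\begin{MainThm}\label{thmC}
For all $n\geq3$ and $q\geq1$,
\[
\pi_q(B\Diff_\partial(D^{2n}))\otimes\bQ\;\cong\;H^q(\GC_{2n})^\vee\oplus
\begin{cases}\bQ&\text{if }q\geq 2n-1\text{ and }q\equiv 2n-1 \bmod 4,\\ 0&\text{otherwise}.\end{cases}
\]
\end{MainThm}

Kupers and Randal-Williams \cite{KRW3,KRW4} had determined these groups for $q\leq 4n-10$ and outside certain bands of degrees. The degrees of the second summand are those of the Pontrjagin--Weiss classes \cite{Wei,KK}. Watanabe \cite{Wat} showed that the trivalent part of graph homology gives a lower bound; see \cite{BW} for later constructions. An answer of the above shape is suggested in \cite[\S3.3]{RW}.

\begin{remark}
For surfaces, the analogue of the stable calculation is a recent theorem of Gaifullin \cite{Gai}. Our argument needs $n\geq3$ and says nothing in dimensions $2$ and $4$.
\end{remark}

\subsection{Overview of the proof}

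Three substantial results are used as input:
\begin{enumerate}[(i)]
\item the stable cohomology of $B\Tor^{2n}_{g,1}$ \cite{KRW1,KRW2};
\item the nilpotence and finite type of this space \cite{KRW2,Kup};
\item the multiple disjunction theorem \cite{GK}.
\end{enumerate}

The map $I$ is given by configuration space integrals, following Kontsevich \cite{Kon}. Decorated graphs are used in this way by Campos--Willwacher \cite{CW} and, for framed bundles, by Prigge \cite{Pri}. Without Pontrjagin classes, our graph complex is one of those studied by Felder--Naef--Willwacher \cite{FNW}. By (i), $I$ is an isomorphism on cohomology in a given degree once $g$ is large.

It remains to descend from large genus to any genus. That large genus carries information about the disc is an idea of Weiss \cite{Wei}, developed in \cite{KRW3}. We use it in a different way. Attach to $W_{g,1}$ any subset $J$ of a collection of $k$ copies of $W_{m,1}$. The resulting Torelli spaces $X_J$ form a $k$-cube. By (iii), $X_\emptyset$ is approximated by the homotopy limit of the $X_J$ with $J\neq\emptyset$, in a range which grows with $k$ and \emph{does not depend on $m$}. A count of degrees gives the same statement for graphs. If $m$ is large, then all the $X_J$ with $J\ne\emptyset$ are in the stable range, and Theorem \ref{thmA} follows, provided that $I$ is a map of cubes.

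Most of the work goes into this proviso. We construct a propagator which vanishes on pairs of points that are far apart in two chosen coordinate directions. A connected graph with a bounded number of vertices then cannot reach from one summand to a distant one, and the integrals commute with stabilisation as differential forms.

\subsection{Structure of the paper}

Section \ref{sec:graphs} defines $\sM_g$ and treats large genus. Section \ref{sec:integrals} constructs the integrals. Section \ref{sec:cubes} contains the two connectivity estimates for cubes, and Section \ref{sec:final} proves Theorem \ref{thmA}. Theorems \ref{thmB} and \ref{thmC} are deduced in Section \ref{sec:applications}.

\section{Graphs and the stable cohomology}\label{sec:graphs}

\subsection{The graph algebra}\label{sec:algebra}

Place $\cH_g$ in degree $n$, and let
\[
\sR=S(\cH_g)\otimes\bQ[p_a,\dots,p_{n-1}],
\]
where $S$ denotes the free graded-commutative algebra. Choose a basis $b_i$ of $\cH_g$, and let $b_i^\#$ be the dual basis, with $\int_{W_g}b_i^\#b_j=\delta_{ij}$. Put
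\[
\omega=\sum_i b_i\otimes b_i^\#\in\sR\otimes\sR,\qquad \epsilon=\sum_i b_ib_i^\#\in\sR .
\]
The element $\omega$ is graded symmetric. For a finite set $V$, let
\[
\sS(V)=\sR^{\otimes V}\otimes\Lambda[\theta_f\mid f\subset V,\ |f|=2],\qquad |\theta_f|=2n-1.
\]
A monomial in $\sS(V)$ is a labelled graph with vertex set $V$, whose edges are the $f$ for which $\theta_f$ occurs. The \emph{weight} of a vertex $v$ is
\[
\wt(v)=|\text{label of }v|+n\cdot\#\{\text{edges at }v\}-2n .
\]
Let $\sS^+(V)$ be spanned by the graphs in which every vertex has positive weight. Define
\[
\sG_g=\bigoplus_{r\geq0}\sS^+(\{1,\dots,r\})_{\Sigma_r},
\]
where the degree of the $r$th summand is lowered by $2nr$. Under disjoint union, this is the free graded-commutative algebra on the connected graphs.

For $f=\{v,w\}$, let $\omega_f$ denote $\omega$ placed in the factors $v$ and $w$. Let $\mu_f:\sS(V)\to\sS(V/f)$ be the algebra map which identifies $v$ with $w$ and kills $\theta_f$. The differential is
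\begin{equation}\label{eq:differential}
\partial=\sum_f(\mu_f-\omega_f)\frac{\partial}{\partial\theta_f}.
\end{equation}
Cutting an edge preserves the weight of each vertex, and contracting one adds the weights of its ends, so $\partial$ is defined on $\sG_g$. It squares to zero, because the partial derivatives anticommute while the operations attached to two different edges commute.

For $i>n/2$, let $\ell_i\in\sG_g$ be the single vertex labelled by $\cl_i$, after substituting $p_n=\epsilon^2$ and $p_j=0$ for $j<a$ and for $j>n$. We set
\[
\sM_g=\sG_g\otimes\Lambda[\sigma_i\mid i>n/2],\qquad |\sigma_i|=4i-2n-1,\qquad\partial\sigma_i=\ell_i .
\]
The weight of a graph is the sum of the weights of its vertices, and $\sigma_i$ has weight $4i-2n$. The \emph{order} of a monomial is the number of its edges and factors $\sigma_i$. The differential preserves weight and lowers order by one, and degree equals weight minus order.

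Let $\val(v)$ be the number of edges at $v$ plus the number of factors from $\cH_g$ in its label. If $v$ carries no Pontrjagin class, then $\val(v)\geq3$ and $\wt(v)=n(\val(v)-2)$. Otherwise $\wt(v)\geq(4a-n)+n(\val(v)-1)$. In both cases $\wt(v)\geq\delta\cdot\val(v)$. Hence a monomial $\gamma\in\sM_g$ with $r$ factors from $\cH_g$ satisfies
\begin{equation}\label{eq:bounds}
\wt(\gamma)\geq|\gamma|\geq\tfrac12\wt(\gamma)\qquad\text{and}\qquad|\gamma|\geq\delta r .
\end{equation}
So $\sM_g$ has finite type and is generated in positive degrees. Filtering the generators by order shows that it is a Sullivan algebra. We write $\sQ_g$ for its complex of indecomposables.

The group $\bG_g$ acts on $\sM_g$. For $h\geq g$, the orthogonal projection $\cH_h\to\cH_g$ preserves $\omega$, so it induces a surjection $\pr:\sM_h\to\sM_g$ of differential graded algebras.

\subsection{The stable range}

Let $\sT_g\subset H^*(\sM_g)$ be the summand of order zero. It is generated by the single vertices $\kappa(x)$, for $x\in\sR$ of degree $>2n$, subject to linearity and the relations
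\begin{equation}\label{eq:relations}
\kappa(xy)=\sum_i\kappa(xb_i)\,\kappa(b_i^\#y)\quad(|x|,|y|>n),\qquad \ell_i=0 .
\end{equation}

Let $\pi:E\to B\Tor^{2n}_{g,1}$ be the universal $W_g$-bundle. Each $b\in\cH_g$ extends uniquely to a class on $E$ which vanishes on the section given by the disc. Using the Pontrjagin classes of the vertical tangent bundle, each $x\in\sR$ therefore gives a \emph{twisted Miller--Morita--Mumford class} $\pi_!(x)$.

\begin{theorem}[Kupers, Randal-Williams]\label{thm:KRW}\mbox{}
\begin{enumerate}[(i)]
\item The space $B\Tor^{2n}_{g,1}$ is nilpotent, with finitely generated homotopy groups. For $g\geq2$ its rational cohomology groups are algebraic representations of $\Gamma_g$.
\item For each $q$ and all sufficiently large $g$, the assignment $\kappa(x)\mapsto\pi_!(x)$ defines an isomorphism $\sT_g\to H^*(B\Tor^{2n}_{g,1};\bQ)$ in degrees $\leq q$. Under it, $\epsilon$ corresponds to the Euler class: $\pi_!(\epsilon x)=\pi_!(ex)$.
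\end{enumerate}
\end{theorem}

Part (i) is \cite[Theorems A and C]{KRW2} together with \cite{Kup}. Part (ii) is \cite[Theorem A]{KRW1} combined with algebraicity. Relation (iv) of that theorem eliminates $e$ in favour of $\epsilon$, and its relations (iii) and (v) then become \eqref{eq:relations}.

The next lemma adapts an invariant-theoretic argument of \cite{FNW,KRW4} to our labels. We use the fundamental theorems of invariant theory \cite[Chapter 11]{Pro} in the following form. The invariants $(\cH_g^{\otimes r})^{\bG_g}$ are spanned by the copies of $\omega^{\otimes r/2}$ indexed by the perfect matchings of $r$ points. These are linearly independent if $r\leq2g$, and for even $n$ if $r\leq4g$.

\begin{lemma}\label{lem:stable}
In degrees $\leq g/2$ we have $H^*(\sM_g)=\sT_g$ and $\sT_g^{\bG_g}=\bQ[\kappa_c]/(\kappa_{\cl_i})$, where $\kappa_c$ is the vertex labelled by $c$ with $e$ replaced by $\epsilon$.
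\end{lemma}

\begin{proof}
By \eqref{eq:bounds} it suffices to work in weights $\leq g$. There a monomial has at most $g$ factors from $\cH_g$. By semisimplicity it is enough to study $(\sM_g\otimes\cH_g^{\otimes s})^{\bG_g}$ for $s\leq g$.

In these weights, $(\sS^+(V)\otimes\cH_g^{\otimes s})^{\bG_g}$ has the following basis. Take a monomial in the odd variables $\theta_f$, the even variables $\omega_f$, and the even variables $\epsilon,p_i$ at each vertex. Then join each of the $s$ extra factors to a vertex or to another extra factor. The only constraint is that all vertices have positive weight.

Filter $(\sG_g\otimes\cH_g^{\otimes s})^{\bG_g}$ by the number of vertices. The associated graded differential is the Koszul differential $\theta_f\mapsto-\omega_f$, which preserves the weight of each vertex. Its cohomology is spanned by the basis elements containing no $\theta_f$ and no $\omega_f$. These have order zero, so the spectral sequence collapses. Thus the cohomology is concentrated in order zero, and it is a free module over the polynomial ring $\bQ[\kappa_c]$ on the vertices which are joined to nothing. For $s=0$ it is this ring.

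The $\ell_i$ are linear in the $\kappa_c$ and have distinct degrees. They are nonzero: every $i>n/2$ is a sum of integers in $[a,n]$, and all coefficients of the Hirzebruch polynomials are nonzero \cite{BB}. So they form a regular sequence, and adjoining the $\sigma_i$ has the effect of dividing by them.
\end{proof}

\section{Configuration space integrals}\label{sec:integrals}

\subsection{A vanishing lemma}

Let $T\to Z$ be an oriented Euclidean vector bundle of even rank, with a metric connection $\nabla$ of curvature $R$. Its Mathai--Quillen form \cite{MQ}, in the conventions of \cite[\S1.6]{BGV}, is a constant multiple $U_T$ of the Berezin integral of
\[
\exp(-\tfrac12|x|^2-i\nabla x-R).
\]
It is a closed Thom form with Gaussian decay. It is multiplicative in direct sums, and it restricts to the Euler form on the zero section.

If $T'\subset T$ is an oriented subbundle of even rank, then
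\begin{equation}\label{eq:MQ}
\int_{T'/Z}U_T=\pm\,\big(\text{Euler form of $T'^\perp$ with its projected connection}\big).
\end{equation}
Indeed, on $T'$ we have $\nabla x=\nabla'x+Ax$, where $A$ is the second fundamental form. Let $e_j$ be a local orthonormal frame of $T'$. A term of top vertical degree contains the top power of $\nabla'x$, which uses up all the odd variables $e_j$. What remains is the Berezin integral over $T'^\perp$ of $\exp(-\frac12|x|^2-iAx-R^\perp)$, where $R^\perp$ is the $T'^\perp$-block of $R$. Gaussian integration in $x$ turns this into $\exp(-R^\perp-\frac12\sum_j(Ae_j)^2)$. By the Gauss equation, $R^\perp+\frac12\sum_j(Ae_j)^2$ is the curvature of the projected connection.

Now let $T$ have rank $2n$. Integrating $U_T$ along rays gives a $(2n-1)$-form $\psi$ on the sphere bundle $S(T)$, whose sign we choose to make its fibre integral $1$. It is invariant under the antipodal map, and $d\psi$ is pulled back from $Z$. For the trivial connection it is the normalised volume form $\vol$.

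For a finite set $A$, let $C_A(T)\to Z$ be the bundle of configurations of distinct points $(x_v)_{v\in A}$ in a fibre of $T$, modulo translation and scaling. For $f=\{v,w\}$ put $x_f=x_v-x_w$, with either choice of sign. Let $\psi_f$ be the pullback of $\psi$ along the direction of $x_f$.

\begin{lemma}\label{lem:hidden}
If $|A|\geq3$ and $F$ is any set of two-element subsets of $A$, then
\[
\int_{C_A(T)/Z}\prod_{f\in F}\psi_f=0 .
\]
\end{lemma}

For the trivial connection this is Kontsevich's vanishing lemma. An equivariant version, up to gauge equivalence, is due to Khoroshkin--Willwacher \cite{KW}. The use of the parameters $s_f$ below follows the treatment of the flat case in \cite{BGa,BH}.

\begin{proof}
Suppose that the graph $(A,F)$ is disconnected. Translating one component gives, at each point, a nonzero vertical tangent vector along which all the directions of the $x_f$ are constant. So the fibre integral vanishes.

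Suppose that it is connected, so that $|F|\geq2$. Let $\Sigma\subset(0,\infty)^F$ be the open simplex $\sum s_f=1$. The map $(x,s)\mapsto([x],(s_f|x_f|)_f)$ is a fibrewise diffeomorphism
\[
(\Conf_A(T)/\text{translations})\times\Sigma\lra C_A(T)\times(0,\infty)^F .
\]
By the definition of $\psi$, our integral is therefore
\[
\pm\int_\Sigma\int_{x\in T^A/T}\prod_{f\in F}U_T(s_fx_f).
\]
Fubini's theorem applies: on the right-hand space the integrand extends smoothly to the Fulton--MacPherson compactification times $[0,\infty)^F$, with Gaussian decay.

The map $x\mapsto(s_fx_f)_f$ embeds $T^A/T$ as a subbundle of $\bR^F\otimes T$ over $Z\times\Sigma$. Its orthogonal complement is $L\otimes T$, where $L_s=D^{-1}H_1(A,F;\bR)\subset\bR^F$ and $D=\operatorname{diag}(s_f)$. By \eqref{eq:MQ}, the inner integral is a constant multiple of the Pfaffian of $R_L\otimes1+1\otimes R_T$. As $T$ has even rank, this Pfaffian is invariant under the full orthogonal group of $L$. So it is a polynomial in the forms $\operatorname{tr}(R_L^j)$, $j\geq1$, with coefficients pulled back from $Z$.

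Let $\Pi$ be the orthogonal projection onto $L$, and let $\Theta=D^{-1}dD$. Then $(1-\Pi)\,d\Pi\,\Pi=-(1-\Pi)\Theta\Pi$. Moreover $\Theta$ is diagonal, hence symmetric with $\Theta\wedge\Theta=0$. It follows that
\[
R_L=\Pi\,d\Pi\,d\Pi\,\Pi=\Pi\Theta(1-\Pi)\Theta\Pi=-(\Pi\Theta\Pi)^2 .
\]
A positive even power of a matrix of $1$-forms has trace zero. So the inner integral is pulled back from $Z$. As $\dim\Sigma>0$, its integral over $\Sigma$ vanishes.
\end{proof}

\subsection{A propagator on Euclidean space}

Write points of $\bR^{2n}=\bR^2\times\bR^{2n-2}$ as $x=(u,z)$. We call $|u-u'|$ the \emph{horizontal distance} of $x$ and $x'$, and put $\langle z\rangle=\sqrt{1+|z|^2}$. Choose a smooth $\chi:[0,\infty)\to[0,1]$ which is $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Define
\[
\Phi(x,x')=\Big(u-u',\ \chi(|u-u'|)\big[\chi\big(\tfrac{\langle z'\rangle}{\langle z\rangle}\big)z-\chi\big(\tfrac{\langle z\rangle}{\langle z'\rangle}\big)z'\big]\Big).
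\]
This map is antisymmetric, and it equals $x-x'$ near the diagonal. It vanishes only on the diagonal: if $|z|\geq|z'|$, the square bracket is $z-\lambda z'$ with $\lambda\in[0,1]$, and $\lambda<1$ only if $|z|>|z'|$.

Let $P_0=(\Phi/|\Phi|)^*\vol$. This is a closed symmetric $(2n-1)$-form on the real oriented blow-up of the diagonal, and it restricts to $\vol$ on the boundary. It has two further properties.
\begin{enumerate}[(P1)]
\item It vanishes where $|u-u'|\geq3$, since there $\Phi/|\Phi|$ takes values in a circle.
\item Where $\langle z\rangle>3\langle z'\rangle$, it is pulled back along $(x,x')\mapsto(x,u')$.
\end{enumerate}

\subsection{A model for the Torelli space}

Let $K\subset\bR^{2n}$ be a nonempty bounded convex open set. Let $M$ be obtained from $\bR^{2n}$ by replacing a disc in $K$ with $W_{g,1}$, and let $M_K\subset M$ be the part which replaces $K$. Thus $H^n_c(M_K;\bQ)=\cH_g$.

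Consider the embeddings $M\to\bR^{2n}\times\bR^\infty$ which are standard outside a compact subset of $M_K$ and which send $M_K$ into $K\times\bR^\infty$. As $K$ is convex, they form a weakly contractible space. Its quotient by the compactly supported Torelli group of $M_K$ is a model for $B\Tor^{2n}_{g,1}$. Let $\mathcal B(K,g)$ be the smooth singular simplicial set of this quotient.

A $\nu$-simplex of $\mathcal B(K,g)$ is thus a bundle of submanifolds $E\subset\Delta^\nu\times\bR^{2n}\times\bR^\infty$, together with a marking of the $n$th cohomology of its fibres by $\cH_g$. Write $c:E\to\bR^{2n}$ for the projection, $E_K=c^{-1}(K)$, and $T$ for the vertical tangent bundle. Let $\overline C_V(E)\to\Delta^\nu$ be the fibrewise Fulton--MacPherson--Axelrod--Singer space of $V$ \cite{AS}. It is proper over the fibrewise power $E^V$. In particular $\overline C_2(E)$ is the blow-up of the diagonal in $E^2$, and its fibrewise boundary is $S(T)$.

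\begin{definition}\label{def:data}
\emph{Integration data} on $E$ consist of the following.
\begin{enumerate}[(i)]
\item A metric and a metric connection on $T$, standard outside a compact subset of $E_K$. They determine $\psi$ and Pontrjagin forms.
\item Closed $n$-forms $\alpha(b)$ with compact support in $E_K$, linear in $b\in\cH_g$, such that $\alpha(b)$ represents $b$ on each fibre. Together with (i), they determine an algebra map $\alpha:\sR\to\cA^*(E)$.
\item A symmetric $(2n-1)$-form $P$ on $\overline C_2(E)$ such that
\begin{enumerate}[(a)]
\item $dP=-\alpha(\omega)$;
\item $P|_{S(T)}-\psi$ is pulled back from $E$;
\item $P=(c\times c)^*P_0$ away from a compact subset of $E_K^2$.
\end{enumerate}
\end{enumerate}
Let $X(K,g)$ be the simplicial set of simplices of $\mathcal B(K,g)$ equipped with integration data.
\end{definition}

Condition (c) makes sense because, away from a large compact subset of $E_K^2$, one of the two points lies where $c$ is fibrewise a diffeomorphism onto its image. Propagators satisfying (a) and (b) go back to \cite{AS,BC}, and conditions like (c) appear in \cite{KT}. The group $\Gamma_g$ acts on $X(K,g)$ by changing the marking.

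\begin{lemma}
The map $X(K,g)\to\mathcal B(K,g)$ is a trivial Kan fibration.
\end{lemma}

\begin{proof}
We must extend integration data from $\partial\Delta^\nu$ to $\Delta^\nu$. Metrics and connections extend by a partition of unity.

The groups $H^*_c(M_K;\bR)$ vanish below degree $n$. For $\nu\geq1$, the obstruction to extending $\alpha(b)$ lies in $H_c^{n+1-\nu}(M_K;\bR)$. This group is zero for $\nu\geq2$. For $\nu=1$ the obstruction is the difference of the classes at the two ends, which is zero. For $\nu=0$ we simply choose the forms.

Next extend $P$ to a symmetric form $P'$ satisfying (b) and (c), by first extending the form on $E$ which appears in (b). Consider the complex of compactly supported forms on $\overline C_2(E_K)$ which vanish over $\partial\Delta^\nu$ and whose restriction to $S(T)$ is pulled back from $E_K$. The form $\beta=dP'+\alpha(\omega)$ is a cocycle of degree $2n$ in this complex. Comparing the exact sequences for restriction to the diagonal shows that the complex is quasi-isomorphic to the corresponding complex of forms on $E_K^2$. So its cohomology in degree $2n$ is $H_c^{2n-\nu}(M_K\times M_K;\bR)$.

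For $\nu>0$ this group is zero. For $\nu=0$ it is $\cH_g\otimes\cH_g\otimes\bR$, and its elements are detected by integration against the forms $\alpha(b)\times\alpha(b')$. By Stokes' theorem and (b), $dP'$ contributes $-\int bb'$ to this integral, while $\alpha(\omega)$ contributes $\int bb'$. So in all cases $\beta=d\beta'$ with $\beta'$ in the complex. After symmetrising $\beta'$, the form $P=P'-\beta'$ is as required.
\end{proof}

For a simplicial set $X$, we write $\cA^*(X)$ for the algebra of compatible families of smooth real forms on its simplices. The de Rham algebra in Theorem \ref{thmA} is $\cA^*(X(K,g))$.

\subsection{The integrals}

A graph $\gamma\in\sS^+(V)$ determines a form $\alpha(\gamma)$ on $\overline C_V(E)$. It is obtained by applying $\alpha$ to the label at each vertex and replacing each $\theta_f$ by the corresponding pullback of $P$.

\begin{lemma}\label{lem:support}
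If $\gamma$ is connected, then $\alpha(\gamma)$ has compact support.
\end{lemma}

\begin{proof}
Let $r=|V|$, and consider a configuration of distinct points at which $\alpha(\gamma)\neq0$. Some vertex lies in $E_K$. Otherwise $\alpha(\gamma)$ would be locally pulled back from $(\bR^{2n})^V$, whereas its degree $|\gamma|+2nr$ exceeds $2nr$. By (c) and (P1), every edge either has both ends in $E_K$ or has horizontal length less than $3$. So all vertices are within horizontal distance $3r$ of $K$.

Choose $\rho$ with $\langle z\rangle<\rho$ on $K$, and suppose that some vertex has $\langle z\rangle>3^r\rho$. By the pigeonhole principle there is a nonempty proper subset $Y\subset V$ with
\[
\langle z_y\rangle>3\max(\rho,\langle z_v\rangle)\qquad\text{for all }y\in Y,\ v\notin Y .
\]
The forms attached to nonconstant labels vanish outside $E_K$. So the vertices in $Y$ have constant labels, and each of them meets at least three edges. If $k_1$ edges have both ends in $Y$ and $k_2$ edges have exactly one, then $2k_1+k_2\geq3|Y|$.

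By (c) and (P2), the product of the forms of these edges is locally pulled back from a manifold of dimension $2n|Y|+2k_2$. Its degree is $(2n-1)(k_1+k_2)$. Since $n\geq3$, we have
\[
(2n-1)k_1+(2n-3)k_2\geq\tfrac{2n-1}{2}(2k_1+k_2)\geq\tfrac{3(2n-1)}{2}|Y|>2n|Y| .
\]
So this product vanishes, which is a contradiction.
\end{proof}

By Fubini's theorem $\alpha(\gamma)$ is therefore integrable for every $\gamma$. We define
\[
I(\gamma)=\int_{\overline C_V(E)/\Delta^\nu}\alpha(\gamma)\in\cA^{|\gamma|}(\Delta^\nu).
\]

\begin{proposition}\label{prop:integral}
This defines a $\Gamma_g$-equivariant map $I:\sG_g\to\cA^*(X(K,g))$ of differential graded algebras. For $x\in\sR$ of degree $>2n$, the form $I(\kappa(x))$ represents $\pi_!(x)$.
\end{proposition}

\begin{proof}
The construction is natural in the simplex and equivariant. As the fibres have even dimension, it is independent of the ordering of the vertices and multiplicative.

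To compute $dI(\gamma)$ for a connected $\gamma$, we apply Stokes' theorem, which Lemma \ref{lem:support} permits. By (a), the term $d\alpha(\gamma)$ gives the summands of \eqref{eq:differential} involving $\omega_f$.

The boundary faces correspond to subsets $A\subset V$ with $|A|\geq2$. The interior of such a face is the bundle $C_A(T)$ over the configuration space of $V/A$. By (b), an edge $f\subset A$ contributes $\psi_f$ plus a form pulled back from this base. All other edges and all labels contribute forms pulled back from the base. For $|A|\geq3$ we expand the product, and every term integrates to zero by Lemma \ref{lem:hidden}. For $|A|=2$ the fibre is a sphere. The integral is then zero unless $A$ is an edge $f$, in which case it is $I(\mu_f\,\partial\gamma/\partial\theta_f)$. The sign is that of the equation of currents $d\,\vol=\delta_0$ on $\bR^{2n}$. Hence $dI=I\partial$.

Finally, compactify the fibres of $E$ to $W_g$ by adding a point. The forms $\alpha(b)$ vanish near this point, so they represent the classes used to define $\pi_!(x)$. The Pontrjagin forms extend by zero. They represent the Pontrjagin classes of the vertical tangent bundle, because the standard framing near infinity in $\bR^{2n}$ extends stably over $S^{2n}$.
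\end{proof}

\subsection{Stabilisation}

Let $K,B_1,\dots,B_l$ be disjoint convex open subsets of a bounded convex open set $K'$. Fix vertices $x_j\in X(B_j,m_j)$, and let $h=g+\sum m_j$. Given a simplex $E$ of $X(K,g)$, insert the constant family $x_j$ over each $B_j$, together with its metric, connection and forms $\alpha(b)$. As propagator take the given forms on pairs of points which both lie over $K$ or both lie over the same $B_j$, and take $(c\times c)^*P_0$ on all other pairs. These forms patch together by (c), and (a) holds because $\omega$ is additive in orthogonal sums.

This defines an injective, $\Gamma_g$-equivariant simplicial map
\[
\iota:X(K,g)\lra X(K',h),
\]
which models stabilisation. Inserting several of the $x_j$ one after another gives the same result as inserting them at once.

\begin{proposition}\label{prop:local}
Let $\gamma\in\sG_h$ be a connected graph with $r$ vertices. If $r=1$, or if each $B_j$ has horizontal distance more than $3r$ from $K$, then $\iota^*I(\gamma)=I(\pr\,\gamma)$ as differential forms.
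\end{proposition}

\begin{proof}
At a configuration with no vertex over $K$, the form $\alpha(\gamma)$ is locally pulled back from a configuration space of a fixed manifold. So it vanishes for degree reasons. This settles the case $r=1$.

In general, at a configuration where $\alpha(\gamma)\neq0$, each edge has both ends over $K$, or has both ends over one $B_j$, or has horizontal length less than $3$. Following paths from a vertex over $K$, we see inductively that all vertices are within horizontal distance $3r$ of $K$. The same holds for $\alpha(\pr\,\gamma)$ on $E$. Over this region $E$ and $\iota(E)$ coincide, with their metrics, connections and propagators, and the forms $\alpha(b)$ belonging to the $x_j$ vanish. So the two integrands agree.
\end{proof}

\section{Application of multiple disjunction}\label{sec:cubes}

Fix $g\geq0$, $k\geq3$ and $m\geq1$, and write $[k]=\{1,\dots,k\}$ and
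\[
c_k=k(n-2)-2n+3 .
\]
Let $B_0$ be the open unit ball about the origin. Let $B_1,\dots,B_k$ be the open unit balls about the vertices of a large regular $k$-gon in $\bR^2\times0$ centred at the origin. For $J\subset[k]$, let $K_J$ be the convex hull of $B_0$ and the $B_j$ with $j\in J$. By enlarging the polygon, we can make the horizontal distance from $K_J$ to $B_j$ as large as we wish for all $j\notin J$.

Choose vertices $x_0\in X(B_0,g)$ and $x_j\in X(B_j,m)$. With the maps $\iota$, the spaces
\[
X_J=X(K_J,g+|J|m)
\]
form a strictly commutative cube, based at the images of $x_0$.

\begin{proposition}\label{prop:GK}
The map $\pi_qX_\emptyset\to\pi_q\holim_{J\neq\emptyset}X_J$ is an isomorphism for $2\leq q<c_k$.
\end{proposition}

\begin{proof}
We use the following theorem \cite[Theorem B]{GK}. Let $N$ be a smooth manifold of dimension $d\geq4$. Let $Q_1,\dots,Q_k$ be compact manifolds, with parts $\partial_0Q_j$ of their boundaries embedded disjointly in $\partial N$. Suppose that $Q_j$ is built from a collar on $\partial_0Q_j$ by attaching handles of index at most $q_j$. Then the cube of embedding spaces $S\mapsto\Emb(\bigsqcup_{j\in S}Q_j,N)$, relative to the $\partial_0Q_j$, is $(3-d+\sum_j(d-q_j-2))$-cartesian.

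Let $M$ be the manifold at the basepoint of $X_{[k]}$, and let $M_J$ be its part over $K_J$. By the construction of $\mathcal B$, the cube $\Omega^2X_J$ is equivalent to the cube $\Omega\Diff_c(M_J)$. Here we use that the Torelli group is a union of path components.

Choose a copy $N_\emptyset$ of $W_{g,1}$ over $B_0$ which contains all the handles there. Let $Q_j$ consist of a similar copy of $W_{m,1}$ over $B_j$, together with a thin radial tube joining it to $N_\emptyset$. Put $N_J=N_\emptyset\cup\bigcup_{j\in J}Q_j$. The complement of $N_J$ in $M_J$ is an open collar, so the inclusions $\Diff_\partial(N_J)\to\Diff_c(M_J)$ are weak equivalences.

The manifold $Q_j$ meets $\partial N_{[k]}$ in a disc, and it is built from a collar on this disc by attaching $n$-handles. By isotopy extension there is a cube of fibre sequences
\[
\Diff_\partial(N_J)\lra\Diff_\partial(N_{[k]})\lra\Emb\Big(\bigsqcup_{j\notin J}Q_j,N_{[k]}\Big).
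\]
The middle cube is constant, and the right-hand cube is $c_k$-cartesian. So the total homotopy fibre of the left-hand cube has trivial homotopy groups in degrees $<c_k-1$. The claim follows.
\end{proof}

We now turn to graphs. Fix a weight $w$. Let $\sM_J\subset\sM_{g+|J|m}$ be the subalgebra generated by the connected graphs and the $\sigma_i$ of weight $\leq w$. It is closed under $\partial$, and by \eqref{eq:bounds} it agrees with $\sM_{g+|J|m}$ in degrees $\leq w/2$. The maps $\pr$ make these algebras into a cube. Let $\sQ_J$ be the indecomposables of $\sM_J$, and put
\[
\sL_J=\Hom(\sQ_J,\bR),\qquad Y_J=\Hom_{\mathrm{cdga}}(\sM_J,\cA^*(\Delta^\bullet)).
\]
By Sullivan's theory \cite{BG}, integration over spheres gives isomorphisms $\pi_qY_J\cong H_q(\sL_J)$ for $q\geq2$.

\begin{proposition}\label{prop:graphcube}
The cube $\Omega^2Y_J$ is equivalent, as a cube of loop spaces, to the loops on a cube of simplicial real vector spaces. The map $\pi_qY_\emptyset\to\pi_q\holim_{J\neq\emptyset}Y_J$ is an isomorphism for $2\leq q<c_k$.
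\end{proposition}

\begin{proof}
Let $\phi:\sQ_J\to\cA^{*-1}(\Delta^\nu)$ anticommute with the differentials, and let $dt$ be the standard form on $S^1=\Delta^1/\partial\Delta^1$. Since $dt\wedge dt=0$, the formula $\gamma\mapsto dt\wedge\phi(\gamma)$ on the augmentation ideal defines a map of differential graded algebras $\sM_J\to\cA^*(S^1\times\Delta^\nu)$. This gives a natural map from the simplicial vector space of all such $\phi$ to $\Omega Y_J$. On $\pi_{q-1}$, for $q\geq2$, it is the isomorphism $H_q(\sL_J)\cong\pi_qY_J$. Looping once more proves the first claim. It also reduces the second to showing that the total fibre of the cube of chain complexes $\sL_J$ has no homology below degree $c_k$.

As a graded vector space, $\sL_{[k]}$ is a direct sum indexed by the set of $j\in[k]$ whose summand $\cH_m$ occurs in the labels. The subcomplex $\sL_J$ is the sum of the terms indexed by subsets of $J$. So the total cofibre is dual to the span of the connected graphs in which all $k$ summands occur.

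Let $\gamma$ be such a graph. Suppose that it has first Betti number $\beta$, that it has $r\geq k$ factors from $\cH_{g+km}$, and that $t$ of its vertices carry Pontrjagin classes. These $t$ vertices have $\val\geq1$ and the others have $\val\geq3$. Hence
\[
2\beta-2+r=\sum_{v\in V}(\val(v)-2)\geq|V|-2t .
\]
Each Pontrjagin class has degree at least $n+1$, so
\begin{align*}
|\gamma|&\geq(2n-1)(\beta-1)-|V|+nr+(n+1)t\\
&\geq(2n-3)(\beta-1)+(n-1)(r+t)\;\geq\;c_k+k .
\end{align*}
The total fibre is the $k$-fold desuspension of the total cofibre, and the claim follows.
\end{proof}

\section{The final comparison argument}\label{sec:final}

Fix $g$ and let $X=X(B_0,g)$. We say that a genus is \emph{stable for degree $q$} if Theorem \ref{thm:KRW}(ii) and Lemma \ref{lem:stable} hold in degrees $\leq q$ for it and for all larger genera.

\subsection{The generators $\sigma_i$}\label{sec:sigma}

To extend $I$ to $\sM_g$ we need a primitive of each form $I(\ell_i)$. The choice matters, and we make it in large genus.

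Fix genus one vertices over the unit balls centred at $(0,\dots,0,3j)$, for $j\geq1$. Let $K'_l$ be the convex hull of $B_0$ and the first $l$ of these balls. We obtain stabilisation maps $X\to X'_l=X(K'_l,g+l)$.

Given $i$, choose $l$ so that $g+l$ is at least $4$ and is stable for degree $4i-2n$. Then $I(\ell_i)=d\tau_i$ for some form $\tau_i$ on $X'_l$. As $\ell_i$ is invariant, $\varphi\mapsto[\varphi^*\tau_i-\tau_i]$ is a $1$-cocycle of $\Gamma_{g+l}$ with values in $H^{4i-2n-1}(X'_l;\bR)$. This representation is algebraic, so the cocycle is a coboundary, by Borel's theorem (recalled in \S\ref{sec:invariants}). After changing $\tau_i$ by a closed form, we may therefore assume that all the forms $\varphi^*\tau_i-\tau_i$ are exact. Define
\[
I(\sigma_i)=\tau_i|_X .
\]
By the case $r=1$ of Proposition \ref{prop:local}, this gives a map $I:\sM_g\to\cA^*(X)$ of differential graded algebras.

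For $\varphi\in\Gamma_g$, the two maps obtained from $I$ by acting on its source and on its target agree on $\sG_g$, and they differ by an exact form $d\beta_i$ on $\sigma_i$. Adding $d(t\beta_i)$, for $t\in[0,1]$, gives a homotopy between them. So $I$ is equivariant on cohomology.

\begin{lemma}\label{lem:cube}
Given $k$, $m$ and $w$, take the polygon of Section \ref{sec:cubes} sufficiently large. Then there is a map of cubes $I_J:\sM_J\to\cA^*(X_J)$ which is given by the integrals on graphs, and such that $I_\emptyset$ is the restriction of $I$.
\end{lemma}

\begin{proof}
A connected graph of weight $\leq w$ has at most $w$ vertices. So if all the relevant horizontal distances exceed $3w$, the integrals commute with the maps in the cube, by Proposition \ref{prop:local}.

It remains to extend each $I(\sigma_i)$ to a primitive of $I(\ell_i)$ on $X_{[k]}$; we then restrict it to the other $X_J$. Let $l$ be the number chosen for $i$. The set $K'_l$ is disjoint from $B_1,\dots,B_k$, and $K_{[k]}$ is disjoint from the balls on the vertical axis. Inserting both families inside one large ball gives a space $X^+$ and a commutative square of inclusions
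\[
X\subset X'_l\subset X^+,\qquad X\subset X_{[k]}\subset X^+ .
\]
The form $I(\ell_i)$ has a primitive $\tau^+$ on $X^+$, and $\tau_i-\tau^+|_{X'_l}$ is closed. In its degree the cohomology of $X'_l$ is spanned by products of one-vertex graphs, so its class extends to $X^+$. Restriction of forms to a simplicial subset is surjective, so the closed form itself extends to a closed form on $X^+$. Adding this to $\tau^+$ gives a primitive on $X^+$ which extends $\tau_i$. Its restriction to $X_{[k]}$ is as required.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

By Theorem \ref{thm:KRW}(i), the space $X$ is nilpotent of finite type. Let $\mathsf N\to\cA^*(X)$ be a minimal model over $\bR$, and lift $I$ up to homotopy to a map $\sM_g\otimes\bR\to\mathsf N$. It suffices to show that this map induces an isomorphism on the cohomology of indecomposables in every degree $q$ \cite{BG}.

\emph{Degrees $q\geq2$.} The map in question is dual to a map
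\begin{equation}\label{eq:pi}
\pi_q(X)\otimes\bR\lra\Hom(H^q(\sQ_g),\bR).
\end{equation}
Choose $k\geq3$ with $c_k>q$, which is possible because $n\geq3$. Put $w=2(q+k+4)$, and choose $m$ stable for degree $q+k+2$. Lemma \ref{lem:cube} gives a map of based cubes $X_J\to Y_J$, which for $J=\emptyset$ induces \eqref{eq:pi}.

Let $J\neq\emptyset$. By Theorem \ref{thm:KRW}(ii), Lemma \ref{lem:stable} and Proposition \ref{prop:integral}, the map $I_J$ induces an isomorphism on real cohomology in degrees $\leq q+k+2$. As $X_J$ is nilpotent of finite type, it follows that
\[
\pi_j(X_J)\otimes\bR\lra\pi_j(Y_J)
\]
is an isomorphism for $2\leq j\leq q+k$.

The homotopy limit over the nonempty subsets of $[k]$ is an iterated homotopy pullback, of depth $k-1$. By Proposition \ref{prop:graphcube}, the resulting Mayer--Vietoris sequences for the $Y_J$ are sequences of real vector spaces in degrees $\geq2$. The five lemma loses one degree at the top of the range at each step, and none at the bottom. Hence the lower map in the square
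\[
\begin{array}{ccc}
\pi_q(X_\emptyset)\otimes\bR&\lra&\pi_q(Y_\emptyset)\\
\downarrow&&\downarrow\\
\pi_q\big(\holim_{J\neq\emptyset}X_J\big)\otimes\bR&\lra&\pi_q\big(\holim_{J\neq\emptyset}Y_J\big)
\end{array}
\]
is an isomorphism. The vertical maps are isomorphisms by Propositions \ref{prop:GK} and \ref{prop:graphcube}. So \eqref{eq:pi} is an isomorphism.

\emph{Degree $q=1$.} By Kreck's theorem \cite{Kre} there is an extension
\[
0\lra\Theta_{2n+1}\lra\pi_1(X)\lra\Hom\big(H_n(W_g;\bZ),S\pi_n(\mathrm{SO}(n))\big)\lra0,
\]
compatible with stabilisation. Here $\Theta_{2n+1}$ is finite. The group $S\pi_n(\mathrm{SO}(n))$ is the image of $\pi_n(\mathrm{SO}(n))$ in $\pi_n(\mathrm{SO}(n+1))$; it has rank one if $n\equiv3\bmod4$ and is finite otherwise. So $\mathsf N^1=H^1(X;\bR)$, of dimension $2g$ or $0$ respectively. Moreover, every class in it extends to large genus, and hence is a combination of one-vertex graphs.

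By \eqref{eq:bounds}, the generators of $\sM_g$ of degree one have weight at most $2$. They are the following:
\begin{enumerate}[(i)]
\item the vertices $\kappa(p_ab)$ with $b\in\cH_g$, if $n\equiv3\bmod4$;
\item the edge with both ends labelled $p_a$, if $n\equiv3\bmod4$;
\item the generator $\sigma_{(n+1)/2}$, if $n$ is odd.
\end{enumerate}
In $\sQ_g$, the generators (ii) and (iii) have the linearly independent differentials $\kappa(p_a^2)$ and $\ell_{(n+1)/2}$. So $H^1(\sQ_g)$ is spanned by the generators (i). The map $H^1(\sQ_g)\otimes\bR\to\mathsf N^1$ is thus a surjection between vector spaces of equal dimension.

This proves that $I$ is a quasi-isomorphism. Finite-dimensional rational representations which become isomorphic over $\bR$ are isomorphic, which gives the first rational statement. The second follows because $\Gamma_g$ acts semisimply on $\sM_g$: it is finite or Zariski dense in $\bG_g$.\qed

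\begin{remark}
As $\sT_g$ is a summand of $H^*(\sM_g)$, it follows that \eqref{eq:relations} is a complete set of relations among the twisted Miller--Morita--Mumford classes on $B\Tor^{2n}_{g,1}$, in every genus and every degree.
\end{remark}

\section{Relation to invariant theory and to discs}\label{sec:applications}

\subsection{The invariant cohomology}\label{sec:invariants}

We use Borel's theorem with the range due to Tshishiku \cite{Tsh}, as stated in \cite[Theorem 2.3]{KRW1}. Let $g\geq4$ and let $U$ be an algebraic representation. In degrees $*<g$ for $n$ odd, and $*<g-1$ for $n$ even, we have
\[
H^*(\Gamma_g;U)=H^*(\Gamma_g;\bQ)\otimes U^{\Gamma_g}.
\]
In these degrees $H^*(\Gamma_g;\bQ)$ is polynomial on classes of degree $4i-2n>0$. By the family signature theorem, the generators may be chosen to pull back to the $\kappa_{\cl_i}$ \cite[\S2]{ERW}.

\begin{proof}[Proof of Theorem \ref{thmB}]
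For $g\geq2$ the group $\Gamma_g$ is Zariski dense in $\bG_g$. So by Theorem \ref{thmA} the invariant cohomology is computed by $\sM_g^{\bG_g}$.

Take $h$ large. By the fundamental theorems of invariant theory, $\pr:\sM_h^{\bG_h}\to\sM_g^{\bG_g}$ is surjective. Its kernel involves only monomials with at least $2g+2$ factors from $\cH_h$ if $n$ is odd, and at least $4g+2$ if $n$ is even. By \eqref{eq:bounds} the kernel lies in degrees $\geq N_g$. So $\pr$ is an isomorphism on cohomology in degrees $<N_g-1$. Lemma \ref{lem:stable} identifies the source with $\bQ[\kappa_c]/(\kappa_{\cl_i})$, and the generators map to the classes of the same name by Theorem \ref{thm:KRW}(ii). This proves the first claim of (i).

If $n$ is odd and $n\neq5$, then $\delta=4a-n$. By \eqref{eq:relations}, $\kappa_{p_a^2}$ is a quadratic expression in the $2g$ classes $\kappa(p_ab_i)$, which have odd degree $\delta$. So its $(g+1)$st power, of degree $N_g$, vanishes on $B\Tor^{2n}_{g,1}$. On the other hand $2a\leq n$, and $\cl_{2a}$ involves $p_{2a}$. So $\kappa_{p_a^2}$ is a nonzero element of the polynomial ring $\bQ[\kappa_c]/(\kappa_{\cl_i})$, and it is not nilpotent there.

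For (ii), consider the Serre spectral sequence of \eqref{eq:fib}. By Borel's theorem and (i), in the stated range of total degrees its $E_2$-term is
\[
\bQ[\kappa_{\cl_i}]\otimes\bQ[\kappa_c]/(\kappa_{\cl_i}).
\]
Both factors consist of permanent cycles, so the spectral sequence collapses in this range. Both claims follow.
\end{proof}

\subsection{Discs}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Section \ref{sec:final}, $\pi_q(B\Diff_\partial(D^{2n}))\otimes\bQ$ has the same dimension as $H^q(\sQ_0)$. For $g=0$ the differential on graphs only contracts edges. So the connected graphs form a direct sum of complexes $\mathsf C_t$, where $t$ is the total number of factors $p_i$ in the labels, and $\mathsf C_0=\GC_{2n}$.

Let $t\geq1$. Call a univalent vertex labelled by a single $p_i$ an \emph{antenna}. Three kinds of graphs are exceptional:
\begin{enumerate}[(i)]
\item the vertex $\kappa(p_i)$, for $n/2<i<n$;
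\item the vertex $\kappa(p_ip_j)$;
\item an edge joining two antennas.
\end{enumerate}
They span a direct summand, on which the differential maps (iii) bijectively to (ii).

Deleting the antennas from any other graph leaves a nonempty connected core. Record each factor $p_i$ at a vertex of the core as a short hair, and each antenna as a long hair. In this way the non-exceptional graphs correspond to the connected cores with $t$ labelled hairs, in which each vertex has at least three edges and hairs in total, and each hair is independently either short or long.

Filter by the number of vertices of the core. The associated graded differential turns one long hair into a short one. For a fixed core with hairs, this gives a tensor product of $t$ acyclic two-term complexes, and we take its coinvariants under a finite group. So the non-exceptional summand is acyclic. The cohomology of $\bigoplus_{t\geq1}\mathsf C_t$ therefore has the basis $\kappa(p_i)$, for $n/2<i<n$.

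Finally, the class of $\partial\sigma_i=\ell_i$ is a nonzero multiple of $\kappa(p_i)$ if $i<n$. If $i\geq n$, then $\ell_i$ lies in $\bigoplus_{t\geq2}\mathsf C_t$, which is acyclic. So $H^*(\sQ_0)$ is the sum of $H^*(\GC_{2n})$ and one copy of $\bQ$ in each degree $4i-2n-1$ with $i\geq n$.
\end{proof}

\end{document}
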